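\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{\addvspace{\medskipamount}\par\noindent{\it Proof}.}
{\unskip\nobreak\hfill$\Box$\par\addvspace{\medskipamount}}

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sc}{\mathbf{Scal}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}

\title{Surgery and positive scalar curvature on contact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which closed contact manifolds carry a contact Riemannian metric of positive scalar curvature. In dimension at least nine we obtain:
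\begin{itemize}
\item Invariance of this property under contact $(\pm1)$-surgery;
\item An $h$-principle: the property depends only on the homotopy class of the almost contact structure;
\item A Gromov-Lawson type theorem for surgeries of codimension at least five;
\item Existence of such a metric on every Stein fillable contact manifold.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(\M,\cH)$ be a closed cooriented contact manifold of dimension $2n+1$. A contact Riemannian structure on it is a contact form $\theta$ with kernel $\cH$, together with a metric
\[
g=\theta^2+d\theta(\cdot,J\cdot),
\]
where $J$ is a complex structure on $\cH$ compatible with $d\theta$, extended by zero on the Reeb field $Z$. We also say that $g$ is compatible with $\theta$. Another constant in front of $d\theta$ gives the same metrics up to homothety.

Baudoin and Wang \cite{BW} proved a curvature dimension inequality for these structures. They deduced compactness and a spectral gap when the Ricci curvature of Tanno's connection outweighs the torsion. Their compactness proof shows that a metric $d\theta(\cdot,J\cdot)+\lambda^{-2}\theta^2$ has positive Ricci curvature, and this metric is homothetic to one compatible with $\lambda^{-2}\theta$. Two questions lie behind results of this kind. Which contact manifolds carry positively curved structures? And what does positivity say about $\cH$? In dimension three, for example, pinched sectional curvature forces $\cH$ to be tight, by Etnyre-Komendarczyk-Massot \cite{EKM} and Ge-Huang \cite{GH}.

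We consider these questions for the trace of the Ricci curvature. If $S^\nabla$ is the horizontal scalar curvature of Tanno's connection and $\tau=\frac12\mathcal L_Zg$ is the torsion, then (see \cite{T})
\[
\Sc(g)=S^\nabla-|\tau|^2-\frac n2 .
\]
So $\Sc(g)>0$ is the scalar form of the competition between curvature and torsion.

\begin{definition}
$(\M,\cH)$ is \textbf{scalar positive} if it has a contact Riemannian structure with $\Sc(g)>0$.
\end{definition}

Classical examples are Sasakian manifolds of positive transverse scalar curvature and unit tangent bundles of large manifolds (see \cite{Bl}). The Riemannian obstructions remain in force. Thus tori and Hitchin's exotic spheres \cite{Hi} carry contact structures by \cite{BEM}, but no scalar positive one. For unconstrained metrics, the existence theory (see \cite{GL}, \cite{St}) rests on the following result.

\begin{theorem}[Gromov-Lawson \cite{GL}, Schoen-Yau \cite{SY}]
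The existence of a metric of positive scalar curvature is preserved by surgeries of codimension at least three.
\end{theorem}

Its proofs do not apply to compatible metrics. For these, the volume form is prescribed by $\theta$ and the Reeb orbits must be unit speed geodesics, so neither bending nor conformal change is available. Connected sum theorems are known for the CR Yamabe constant (\cite{CCH}, \cite{Di}), but they concern $S^\nabla$ alone and do not control the torsion. We know of no earlier surgery theorem for scalar positivity.

Our goal is to provide such a theory. The first result says that scalar positivity sees nothing of a contact structure beyond its homotopy class.

\begin{theorem}\label{A}(See Theorems \ref{legendrian} and \ref{hprinciple})
Let $2n+1\ge9$. Scalar positivity is preserved by contact $(+1)$- and $(-1)$-surgery along every Legendrian sphere. If one contact structure on $\M$ is scalar positive, then so is every contact structure homotopic to it through almost contact structures.
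\end{theorem}

The second result is an analogue of the Gromov-Lawson theorem. Recall that an almost complex manifold induces an almost contact structure on its boundary.

\begin{theorem}\label{B}(See Section \ref{bordism})
Let $2n+1\ge9$. Let $W$ be a compact almost complex cobordism from $\M_0$, which may be empty, to $\M_1$, built on $\M_0$ with handles of index at most $2n-3$. If the almost contact class of $\M_0$ contains a scalar positive contact structure, then every contact structure in the almost contact class of $\M_1$ is scalar positive.
\end{theorem}

In dimension at least nine, the following contact manifolds are therefore scalar positive (see Corollary \ref{examples}):
\begin{enumerate}
\item \textbf{Stein fillable manifolds}, and all contact structures homotopic to Stein fillable ones, whether tight or overtwisted;
\item \textbf{Spheres}: every contact structure on the standard $S^{2n+1}$, if $n\not\equiv3\pmod4$;
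\item \textbf{Almost complex boundaries} $\M=\p W$ for which the pair $(W,\M)$ is $4$-connected. These include manifolds with no Stein filling.
\end{enumerate}

The paper is organized as follows. In Section \ref{normal} we show that a contact Riemannian structure of positive scalar curvature can be put in any normal form along a submanifold of codimension at least three. The source of positivity is a deformation of $J$ alone, whose first variation is of order $r^{-2}$ at distance $r$ from the submanifold. Section \ref{leg} is the core of the paper. There we push such a deformation far beyond the linear regime and shrink a Legendrian sphere to the tip of a K\"ahler cone. The geodesic flow acts on this cone by isometries, so a Dehn twist can be inserted at negligible cost. In Section \ref{bordism} we modify $\M$ along contact submanifolds of codimension four, where a small normal $\C P^1$ dominates all other curvature terms. The $h$-principles of Gromov and of Eliashberg-Murphy then give Theorem \ref{B}.

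Our results do not cover dimensions three, five and seven, or general surgeries of codimension three and four. They say nothing about positive Ricci curvature. In particular we leave open:

\begin{conjecture}
A simply connected contact manifold of dimension at least nine is scalar positive as soon as it carries some Riemannian metric of positive scalar curvature.
\end{conjecture}

\section{A normal form along submanifolds}\label{normal}

In a local orthonormal frame with $[e_i,e_j]=\sum_kc_{ij}^ke_k$ and $a_i=\sum_jc_{ij}^j$, the scalar curvature of any metric is
\begin{equation}\label{frame}
\Sc=2\sum_ie_i(a_i)-\sum_ia_i^2-\frac14\sum_{i,j,k}(c_{ij}^k)^2-\frac12\sum_{i,j,k}c_{ij}^kc_{ik}^j .
\end{equation}
Given a contact form $\theta$ and any metric $G$, the polar decomposition of $d\theta|_\cH$ with respect to $G$ produces a compatible metric $\cP(\theta,G)$. Its value at a point is a smooth function of the values of $\theta$, $d\theta$ and $G$, and $\cP(\theta,G)=G$ if $G$ is already compatible. We often use that $|d\chi|^2\le C\chi$ for a smooth, compactly supported function $\chi\ge0$.

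Let $N$ be a submanifold of codimension $d\ge3$ transverse to $\cH$, with a fixed tubular neighborhood. The carr\'e du champ $\Gamma(f_1,f_2)=\langle\nabla_\cH f_1,\nabla_\cH f_2\rangle$ is positive definite on the conormal bundle of $N$. Let $r$ be the dual norm, viewed as a function on the tube, and set
\[
E=\nabla_\cH r\otimes\nabla_\cH r-J\nabla_\cH r\otimes J\nabla_\cH r .
\]
As an endomorphism, $E$ is symmetric and trace free, kills $Z$, and anticommutes with $J$. Hence, for any function $F$, the metric
\[
g^F=g(e^{FE}\cdot,\cdot)
\]
is compatible with $\theta$ away from $N$. The tensor $r^2E$ is smooth across $N$.

Choose local coordinates $(y,x)$, with $x$ linear on the fibers and $r=|x|$. The matrix $A^{ij}=dx^i(J\nabla_\cH x^j)|_N$ is skew and has operator norm at most $1$. The normal components of $E$ are
\[
E^{ij}=E_0^{ij}+O(r),\qquad E_0^{ij}=r^{-2}\big(x^ix^j-(Ax)^i(Ax)^j\big).
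\]
The field $Ax$ is divergence free and kills $r$. So, for a function $s$ of $t=\log r$, with a dot for $d/dt$,
\begin{equation}\label{divdiv}
\sum_{i,j}\p_i\p_j\big(sE_0^{ij}\big)=\frac{\ddot s+a\dot s+bs}{r^2},
\end{equation}
where, with $\hat x=x/r$ and $|A|$ the Hilbert-Schmidt norm,
\[
a=2d-3+|A\hat x|^2,\qquad b=(d-1)(d-2)+|A|^2-2|A\hat x|^2 .
\]
Since $A$ is skew, $|A|^2\ge2|A\hat x|^2$. Thus $3\le a\le2d-2$ and $b\ge2$.

\begin{lemma}\label{bump}
Let $\chi\in C_0^\infty(N,[0,1])$, extended to be constant on the fibers. Let $s:\R\to[0,1]$ be smooth with $\dot s,\ddot s$ bounded. Assume that at each point either
\[
\dot s\ge0\ \text{ and }\ \ddot s\ge-\frac s2,\qquad\text{or}\qquad|\dot s|+|\ddot s|\le\frac s{2d}.
\]
There are $C,r_0>0$ such that for all small $\e>0$ and all $\delta>0$, the function $F=\e\chi\,s(\log(r/\delta))$ satisfies
\[
\Sc(g^F)\ge\Sc(g)+\frac{\e\chi s}{2r^2}-C\e\qquad\text{on }0<r\le r_0 .
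\]
The constants are uniform over compact families of structures.
\end{lemma}

\begin{proof}
Put $\|s\|=s+|\dot s|+|\ddot s|$. In both cases $\ddot s+a\dot s+bs\ge\|s\|$. The tensor $k=FE$ satisfies
\[
|k|\le C\e\chi s,\quad|\nabla k|\le C\e\|s\|\Big(\frac\chi r+\sqrt\chi\Big),\quad|\nabla^2k|\le C\e\|s\|\Big(\frac\chi{r^2}+1\Big).
\]
As $k$ is trace free, the first variation of scalar curvature is $\mathrm{div}\,\mathrm{div}\,k-\langle\mathbf{Ric},k\rangle$. Only the second derivatives of $E_0$ and $s$ in the variables $x$ contribute at order $r^{-2}$. By \eqref{divdiv}, the first variation is therefore at least
\[
\e\|s\|\Big(\frac\chi{r^2}-C\frac{\sqrt\chi}r-C\Big).
\]
The remainder is bounded by $C(|k||\nabla^2k|+|\nabla k|^2+|k|^2)\le C\e^2\|s\|(\chi r^{-2}+1)$. We conclude with $C\sqrt\chi/r\le\chi/(4r^2)+C^2$.
\end{proof}

We now interpolate slowly in $\log r$, a standard device in such problems (compare \cite{GL}, \cite{BH}).

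\begin{proposition}\label{normalform}
Assume that $\Sc(g)>0$, and let $K\subset N$ be compact. Let $(\theta_1,g_1)$ be a contact Riemannian structure for $\cH$ defined near $K$, with $\theta_1=\theta$ at the points of $N$ and $\Sc(g_1)>0$ on $K$. Then $(\M,\cH)$ has a contact Riemannian structure of positive scalar curvature that equals $(\theta_1,g_1)$ near $K$.
\end{proposition}

\begin{proof}
Using a cutoff and $\cP$, extend $(\theta_1,g_1)$ to $\M$ so that it equals $(\theta,g)$ outside a small neighborhood of $K$, keeping $\theta_1=\theta$ along $N$. Next replace $g_1$ by $g_1^F$ with $F=\psi r^2$, where $r$ is formed with $g_1$ and $\psi\ge0$ is supported near $K$ but away from it. By \eqref{divdiv}, this adds exactly $\psi(d^2+d+|A|^2)$ to the scalar curvature at the points of $N$. We may therefore assume that $\Sc(g_1)>0$ along all of $N$.

For $q\in[0,1]$ set
\[
\theta_q=(1-q)\theta+q\theta_1,\qquad g_q=\cP\big(\theta_q,(1-q)g+qg_1\big).
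\]
Choose $\chi$ equal to $1$ near the projection to $N$ of the set where these depend on $q$. Each $g_q$ has its own $r$ and $E$, and the functions $r$ are mutually comparable. Fix two profiles as in Lemma \ref{bump}:
\begin{itemize}
\item $s_+$ is positive, equals $1$ on $(-\infty,0]$, and decays slowly and exponentially at $+\infty$;
\item $s_-$ increases from $0$ near $-\infty$ to $1$ on $[0,\infty)$. It is obtained by stretching such a function that is convex where it is at most $1/2$.
\end{itemize}
Fix $\e$ so small that $C\e$ is less than the minimum of $\Sc(g)$ on $\M$, and of $\Sc(g_1)$ on $N\cap\mathrm{supp}\,\chi$. We define the new structure in three zones.

\emph{Outer zone.} For $r\ge\delta$ use $(\theta,g^F)$ with $F=\e\chi s_+(\log(r/\delta))$, cut off to zero across $r_0/2\le r\le r_0$. On the cutoff region $g^F\to g$ in $C^2$ as $\delta\to0$. Elsewhere Lemma \ref{bump} applies. So the scalar curvature is positive for small $\delta$.

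\emph{Middle zone.} Let $G_q=g_q^{\e\chi}$. Let $q(\log r)$ pass from $0$, for $r\ge\delta$, to $1$, for smaller $r$, with its first three derivatives bounded by $\eta$. Use
\[
\theta'=\theta_{q(\log r)},\qquad g'=\cP\big(\theta',G_{q(\log r)}\big).
\]
Where $\chi<1$ nothing depends on $q$, and Lemma \ref{bump} with $s=1$ gives positivity. Where $\chi=1$ it gives $\Sc(G_q)\ge c\e r^{-2}-C$ for each fixed $q$. Near a given point, compare $(\theta',g')$ with the structure obtained by freezing $q$ at that point. Since $\theta_1-\theta=O(r)$, the differences in $\theta$, $d\theta$ and $G$ have $j$-th derivatives $O(\eta r^{-j})$ for $j\le2$. The same then holds for the difference in the metrics. Hence
\[
\Sc(g')\ge(c\e-C\eta)r^{-2}-C,
\]
which is positive when $\eta$ and $\delta$ are small.

\emph{Inner zone.} Closer to $N$ use $(\theta_1,g_1^F)$ with $F=\e\chi s_-(\log(r/\delta'))$. Take $\delta'$ so small that $F=\e\chi$ on the overlap with the middle zone. Lemma \ref{bump} gives positivity, and $F=0$ near $N$.
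\end{proof}

\section{Legendrian surgery and the $h$-principle}\label{leg}

Throughout this section $m=n-1\ge3$.

\subsection{Invariant metrics near a Legendrian sphere}

On $T^*S^n$ put $\mu=|p|$. Off the zero section the Liouville form is $\mu\sigma$, where $\sigma$ is the canonical contact form on the unit cotangent bundle $\Sigma=SO(n+1)/SO(n-1)$. The Reeb field $R$ of $\sigma$ generates the geodesic flow $\phi_t$. The bundle $\ker\sigma$ splits into horizontal and vertical parts of rank $m$, with standard metrics $g_h$ and $g_v$. The sum $g_h+g_v$ is invariant under $\phi_t$.

For positive functions $u,v$ of $(\mu,z)$, the metric
\begin{equation}\label{ansatz}
g=\theta^2+\frac{d\mu^2}u+u\,\sigma^2+v\,g_h+\frac{\mu^2}v\,g_v
\end{equation}
is compatible with $\theta=dz+\mu\sigma$ on $T^*S^n\times\R$. It is smooth across $\mu=0$ if $u$ and $v$ are smooth in $(\mu^2,z)$ and agree at $\mu=0$. We write $g_0$ for the metric with $u=v=1$.

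\begin{lemma}
The metric \eqref{ansatz} has scalar curvature
\begin{align}\label{scal}
\Sc(g)={}&-\mu^{-m}\p_\mu^2(\mu^mu)+m^2\Big(\frac1v+\frac v{\mu^2}\Big)-\frac m{2u}\Big(\frac v\mu-\frac\mu v\Big)^2\notag\\
&-\frac{mu}2\Big(\p_\mu\log\frac v\mu\Big)^2-\frac n2-\mathcal Z,
\end{align}
where
\[
\mathcal Z=\frac12(\p_z\log u)^2+\frac m2\Big(1+\frac{\mu^2}u\Big)(\p_z\log v)^2+\mu^2\p_z^2\Big(\frac1u\Big).
\]
\end{lemma}

\begin{proof}
First freeze $z$, omit $\theta^2$, and put $w=\mu^2/v$. By the formula for homogeneous metrics \cite[Chapter 7]{Be}, the orbit $\Sigma$ has scalar curvature
\[
\frac mu+m^2\Big(\frac1v+\frac1w\Big)-\frac m2\Big(\frac u{vw}+\frac v{uw}+\frac w{uv}\Big).
\]
Its volume density is $\mathcal V=\sqrt u\,\mu^m$. With a prime for $\sqrt u\,\p_\mu$ and $II$ for the second fundamental form, the radial direction adds
\[
-2\frac{\mathcal V''}{\mathcal V}+\Big(\frac{\mathcal V'}{\mathcal V}\Big)^2-|II|^2
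=-\mu^{-m}\p_\mu^2(\mu^mu)+\frac{mu}{2\mu^2}-\frac{mu}2\Big(\p_\mu\log\frac v\mu\Big)^2 .
\]
The sum of these gives the first four terms of \eqref{scal}.

Now apply \eqref{frame} to $g$. Use $e_0=\p_z$, $e_1=\sqrt u\,\p_\mu$, $e_2=(R-\mu\p_z)/\sqrt u$, and rescaled frames of the two parts of $\ker\sigma$. There are three kinds of new structure functions, and they produce no mixed terms. The functions $c_{ij}^0=-d\theta(e_i,e_j)$ contribute $-n/2$. The diagonal functions $c_{0j}^j$ contribute $-\frac12(\p_z\log u)^2-\frac m2(\p_z\log v)^2$. The diagonal functions $c_{2j}^j$ contribute
\[
e_2e_2\log u-\frac12(e_2\log u)^2-\frac m2(e_2\log v)^2=-\mu^2\p_z^2\Big(\frac1u\Big)-\frac{m\mu^2}{2u}(\p_z\log v)^2 .
\]
\end{proof}

In particular $\Sc(g_0)=n(n-1)-\frac m2\mu^2-\frac n2$, which is positive for $\mu\le1$.

\subsection{Shrinking the sphere}

Put $\kappa=11/10$ and $\gamma_1=1+(m-1)/\kappa$.

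\begin{proposition}\label{shrink}
Let $T>0$ and let $\mu_0$ be sufficiently small. There is a smooth metric of the form \eqref{ansatz} on $\{\mu\le\mu_0,\ |z|\le2T\}$ that has positive scalar curvature, equals $g_0$ near the boundary, and satisfies
\begin{equation}\label{cone}
v=\mu,\quad u=\mu/\gamma_1\qquad\text{for }\mu_1\le\mu\le e\mu_1,\ |z|\le T .
\end{equation}
Here $\mu_1>0$ can be made arbitrarily small.
\end{proposition}

\begin{proof}
Fix $\chi(z)\in[0,1]$, equal to $1$ on $[-T,T]$ and supported in $(-2T,2T)$. Put $t=\log\mu$. For a profile $s(t)\in[0,1]$ to be chosen, set
\[
I(t)=\int_t^\infty s,\quad\varsigma=\chi s,\quad k=\kappa\varsigma,\quad\gamma=1+(m-1)\varsigma,\quad u=e^{-\kappa\chi I},\quad v=\gamma u .
\]
Then $\p_t\log u=k$, and \eqref{scal} becomes
\begin{equation}\label{scal2}
\Sc(g)=\frac u{\mu^2}\,\mathcal S+\frac{m^2}v+\frac mu\Big(1-\frac{\mu^2}{2v^2}\Big)-\frac n2-\mathcal Z,
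\end{equation}
where
\begin{align*}
\mathcal S&=P(\varsigma)+\dot\varsigma\Big(-\kappa+\frac{m(m-1)(1-k)}\gamma-\frac{m(m-1)^2}{2\gamma^2}\,\dot\varsigma\Big),\\
P(\varsigma)&=m^2\gamma-\frac m2\gamma^2-(m+k)(m+k-1)-\frac m2(k-1)^2 .
\end{align*}
The quadratic polynomial $P$ is concave, $P(0)=0$, and
\[
P(1)=\frac{m^3}2-\Big(m+\frac{11}{10}\Big)\Big(m+\frac1{10}\Big)-\frac m{200}>\frac34\qquad\text{for }m\ge3 .
\]
This is where the dimension enters. Thus $P(\varsigma)\ge\frac34\varsigma$. Since $m(m-1)>\kappa$, for small $\eta=\eta(m)>0$ we have $\mathcal S\ge\varsigma/2$ wherever
\begin{equation}\label{slow}
|\dot s|\le\eta s,\qquad\text{or}\qquad s\le\eta\ \text{ and }\ 0\le\dot s\le2s .
\end{equation}
We also require $(m-1)^2\eta\le\frac12\log2$.

\emph{Step 1: the profile.} In order of increasing $t$, the smooth function $s$ consists of five pieces.
\begin{enumerate}
\item[(i)] For $t\le t_1=\log\mu_1$ it increases to $1/\kappa$. It is a multiple of $e^{2t}$ near $-\infty$.
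\item[(ii)] It equals $1/\kappa$ on $[t_1,t_1+1]$.
\item[(iii)] It increases from $1/\kappa$ to $1$.
\item[(iv)] It equals $1$ on an interval of length $L$ ending at $\log\delta$.
\item[(v)] It decreases from $1$, and is eventually a multiple of $e^{-\eta t}$.
\end{enumerate}
The pieces (i), (iii) and (v) are translates of fixed functions satisfying \eqref{slow}. Finally, we multiply (v) by a cutoff that equals $1$ for $\mu\le\mu_0/2$ and vanishes near $\mu_0$ and beyond. Constants below may depend on these shapes and on $\chi$, but not on $\mu_0$, $\delta$ or $L$. By (i), the metric is smooth at $\mu=0$. On $\mu_0/2\le\mu\le\mu_0$ it converges to $g_0$ in $C^2$ as $\delta\to0$, so only the region $\mu\le\mu_0/2$ needs attention.

Let $y(t)$ be the value of $\log(v/\mu)$ where $\chi=1$. Then
\[
\dot y=\kappa s-1+\dot\gamma/\gamma,\qquad y(\log\delta)=\log(1/\delta)+O(1).
\]
So $y$ is constant on (ii), nondecreasing on (iii), and has slope $1/10$ on (iv). For small $\delta$ we can therefore choose $L$ so that $y=0$ on (ii). This gives \eqref{cone}, with $\mu_1\le\delta$.

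\emph{Step 2: the bound $2v^2\ge\mu^2$.} As $\log v$ is concave in $\chi$ and vanishes for $\chi=0$, it suffices to treat $\chi=1$. On (ii)--(iv) we have $y\ge0$. On (v), $I\le C$, so $v\ge e^{-\kappa C}\ge\mu$ if $\mu_0$ is small. On (i), put $x=1/\kappa-s(t)$. Since $0\le\dot s\le2\eta$ there,
\[
y(t)=\kappa\int_t^{t_1}\Big(\frac1\kappa-s\Big)-\log\frac{\gamma_1}{\gamma(t)}\ge\frac{x^2}{4\eta}-(m-1)x\ge-(m-1)^2\eta .
\]
This proves the bound. It follows that $u\ge\mu/(2m)$. Also $v\le m$, so $m^2/v-n/2\ge1$. Hence \eqref{scal2} yields
\[
\Sc(g)\ge\frac{\chi su}{2\mu^2}+1-\mathcal Z\qquad\text{for }\mu\le\mu_0/2 .
\]

\emph{Step 3: the derivatives in $z$.} From $\chi'^2\le C\chi$ and $\mu^2/u\le2m\mu$ we get
\[
\mathcal Z\le C\chi(I+s)^2+C\mu I .
\]
Since $I\le|\log\mu|$, the last term is at most $1/2$ if $\mu_0$ is small. It remains to check that $C(I+s)^2\le su/(2\mu^2)$.
\begin{itemize}
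\item On (v) we have $I\le Cs$ and $su/\mu^2\ge cs/\mu$.
\item On (ii)--(iv) we have $I\le|\log\mu|$ and $su/\mu^2\ge c/\mu$.
\item On (i) we have $I\le I(t_1)+C\le|\log\mu_1|+C$. The first inequality gives $u\ge c\mu_1$. Also $s\ge c(\mu/\mu_1)^2$, so $su/\mu^2\ge c/\mu_1$.
\end{itemize}
In each case the required inequality holds once $\mu_0$ is small. Thus $\Sc(g)\ge1/2$ for $\mu\le\mu_0/2$.
\end{proof}

\subsection{Inserting a Dehn twist}

A generalized Dehn twist of $T^*S^n$, or its inverse, is a map that acts by $\phi_{a(\mu)}$ on the level $\mu$, where $a=\pm\pi$ near $0$ and $a$ vanishes for large $\mu$. It is smooth because $\phi_{\pm\pi}$ is the antipodal map. Contact $(\pm1)$-surgery along a parametrized Legendrian sphere consists of cutting along a copy of $D^*S^n$ transverse to the Reeb flow and regluing by one of these maps. The result does not depend on the choices. The $(-1)$-surgery is Weinstein surgery, and a $(+1)$-surgery is undone by a $(-1)$-surgery. We refer to \cite[Section 9]{Av} for these facts.

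\begin{theorem}\label{legendrian}
Let $n\ge4$. If $(\M,\cH)$ is scalar positive, then so is the result of contact $(+1)$- or $(-1)$-surgery along any Legendrian sphere.
\end{theorem}

\begin{proof}
Let $(\theta,g)$ have positive scalar curvature. Near the sphere there are coordinates in which $\theta=dz+\mu\sigma$ \cite[Section 6.2]{Ge}. The submanifold $N=\{\mu=0\}$ has codimension $n$ and is tangent to $Z$. By Proposition \ref{normalform} we may assume that $g=g_0$ near the sphere. We then insert the metric of Proposition \ref{shrink}. On the shell \eqref{cone} it equals $\theta^2+h$, where
\[
h=\gamma_1\frac{d\mu^2}\mu+\frac\mu{\gamma_1}\sigma^2+\mu(g_h+g_v)
\]
is a cone. By \eqref{scal}, $\Sc(h)=\big(2m^2-m(m+1)/\gamma_1\big)/\mu>0$.

Fix $\vartheta(z)$, equal to $0$ near $(-\infty,-T]$ and to $\pm\pi$ near $[T,\infty)$. Let $\beta(\mu)=\beta_0(\mu/\mu_1)$, where $\beta_0$ is a fixed cutoff equal to $1$ on $[0,3/2]$ and to $0$ on $[2,\infty)$. On the shell put $f=1+\vartheta'(z)\mu\beta(\mu)$ and
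\[
\theta'=f\,dz+\mu\sigma,\qquad g'=\theta'^2+\gamma_1\frac{d\mu^2}\mu+\frac\mu{\gamma_1}(\sigma+f_\mu dz)^2+\mu(g_h+g_v).
\]
We have $d\theta'=d\mu\wedge(\sigma+f_\mu dz)+\mu\,d\sigma$ and $f-\mu f_\mu=1+O(\mu_1)$. So $\theta'$ is a contact form and $g'$ is compatible with it.

Set $\mu=\mu_1\hat\mu$ and $z=z_0+\sqrt{\mu_1}\,\hat z$. The function $f_\mu$ is bounded, together with its derivatives in $(\hat\mu,\hat z)$. Hence $\mu_1^{-1}g'$ converges smoothly to $d\hat z^2+h$ as $\mu_1\to0$, uniformly in $z_0$. Therefore $\Sc(g')>0$ when $\mu_1$ is small.

Where $\beta=0$ or $\vartheta'=0$, the pair $(\theta',g')$ equals $(\theta,g)$. Where $\beta=1$, it equals $\Psi^*(\theta,g)$, with
\[
\Psi(\mu,x,z)=(\mu,\phi_{\vartheta(z)}x,z),\qquad x\in\Sigma .
\]
Let $B=\{\mu\le\frac54\mu_1,\ |z|\le T\}$. The map $\Psi$ is smooth near $\p B$. Indeed, near the bottom face it is the identity, and near the top face it is the antipodal map, which preserves $(\theta,g)$. We remove $B$ and glue it back by $\Psi$. We use $(\theta,g)$ on $B$, the pair $(\theta',g')$ on the part of the shell outside $B$, and $(\theta,g)$ elsewhere. This gives a contact Riemannian manifold of positive scalar curvature.

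The Reeb field of $\theta'$ is a positive multiple of $\p_z-f_\mu R$. So the modified region is still a flow box over $D^*S^n$. The flow from its bottom to its top is now $\phi_{a(\mu)}$, with $a=\mp\pi(\mu\beta)'$. This is a Dehn twist or its inverse, and both occur as the sign of $\vartheta$ varies. We have thus performed the two contact surgeries.
\end{proof}

\subsection{The $h$-principle}

We use two results of contact topology, valid in dimension at least five.
\begin{itemize}
\item On a closed connected manifold, every almost contact class contains an overtwisted contact structure, unique up to isotopy (Borman-Eliashberg-Murphy \cite{BEM}).
\item Contact $(+1)$-surgery along a loose Legendrian sphere gives an overtwisted manifold (Casals-Murphy-Presas \cite[Theorem 1.1]{CMP}).
\end{itemize}
Passing through an overtwisted structure in order to relate two contact manifolds by surgeries is an idea that appears in Conway-Etnyre \cite{CE}.

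\begin{theorem}\label{hprinciple}
Let $n\ge4$, and let $\cH_0,\cH_1$ be contact structures on $\M$ that are homotopic as almost contact structures. If $\cH_0$ is scalar positive, then so is $\cH_1$.
\end{theorem}

\begin{proof}
We may take $\M$ connected. After an isotopy, the two structures agree on a Darboux ball. Since $SO(2n+1)/U(n)$ is simply connected, the homotopy can be taken constant on this ball. Perform $(+1)$-surgery on both structures along the same loose Legendrian sphere in the ball. The results are overtwisted and homotopic, hence isotopic. So $\cH_1$ is obtained from $\cH_0$ by a $(+1)$-surgery followed by a $(-1)$-surgery, and Theorem \ref{legendrian} applies twice.
\end{proof}

\section{Surgery in codimension at least five}\label{bordism}

\subsection{Modifications along contact submanifolds}

On $\C^2$ put $\nu=|w|^2/2$, and write the standard Liouville form as $\nu\varpi$, where $\varpi$ is the standard contact form of $S^3$. Let $g_Q$ be the round metric on $\C P^1$ with area form $d\varpi$. Its scalar curvature is $4$.

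Let $Y\subset\M$ be a closed contact submanifold of codimension four with trivialized conformal symplectic normal bundle. Near $Y$, the distribution $\cH$ is the kernel of $\theta_Y+\nu\varpi$ on $Y\times\C^2$, where $\theta_Y=\theta|_Y$ \cite[Section 2.5]{Ge}. Let $(X,\lambda)$ be a compact Liouville cobordism from $Y$ to a contact manifold $Y'$. After scaling $\lambda$ and adding a piece of symplectization, we may assume that $\lambda=e^t\theta_Y$ and $\lambda=e^t\theta_{Y'}$ on the two collars, with $t=0$ on the boundary.

For small $\e$, let $D^4=\{\nu\le\e\}$, and attach $(X\times D^4,\lambda+\nu\varpi)$ to the symplectization $\M\times[-1,0]$ along $Y\times D^4$. The two Liouville forms match under $w\mapsto e^{-t/2}w$. After rounding corners we get a Liouville cobordism from $\M$ to
\begin{equation}\label{pieces}
\M'=\big(\M\setminus\{\nu<\e\}\big)\ \cup\ \big(X\times S^3\big)\ \cup\ \big(Y'\times D^4\big).
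\end{equation}
The contact structure on the middle piece is $\ker(\lambda+\e\varpi)$.

\begin{proposition}\label{fibered}
If $\M$ is scalar positive, then so is $\M'$ for small $\e$.
\end{proposition}

\begin{proof}
Let $g_Y=\theta_Y^2+h_Y$ be any metric compatible with $\theta_Y$, and let $\tau_Y$ be its torsion. We use Calabi's ansatz in the normal directions (see \cite{HS}). For $u=u(\nu)>0$, the metric
\[
g_u=(\theta_Y+\nu\varpi)^2+h_Y+\frac{d\nu^2}u+u\,\varpi^2+\nu g_Q
\]
is compatible with $\theta_Y+\nu\varpi$. It is smooth at $\nu=0$ if $u$ is smooth and $u=2\nu+O(\nu^2)$. Let $R$ now be the Reeb field of $\varpi$, and $Z_Y$ that of $\theta_Y$. Apply \eqref{frame} to a frame containing $\sqrt u\,\p_\nu$ and $(R-\nu Z_Y)/\sqrt u$. This gives
\[
\Sc(g_u)=\frac{4-(\nu u)''}\nu+\Sc(g_Y)-1-\frac{\nu^2}u|\tau_Y|^2 .
\]
In particular, for a constant $C_Y$ depending only on $g_Y$,
\begin{equation}\label{calabi}
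\Sc(g_u)\ge\frac{4-(\nu u)''}\nu-C_Y\qquad\text{if }u\ge\nu^2 .
\end{equation}
We construct metrics on the three pieces of \eqref{pieces} that all have $u=\nu^2$ near the interfaces.

\emph{The first piece.} Put $u_0=2\nu-\alpha\nu^2$, where $6\alpha\ge C_Y+2$. By \eqref{calabi} and Proposition \ref{normalform}, we may assume that the structure of $\M$ is $(\theta_Y+\nu\varpi,g_{u_0})$ on $\nu\le\nu_0$. Take $\nu_0$ so small that $D=\nu u_0-\nu^3$ is convex on $[0,\nu_0]$. Define $D_\delta$ by
\[
D_\delta(0)=D_\delta'(0)=0,\qquad D_\delta''=\beta_0(\nu/\delta)D'',
\]
where $\beta_0$, with values in $[0,1]$, is the cutoff used above. Then $D_\delta$ is convex, $0\le D_\delta\le D$, and $D_\delta\to0$ in $C^2([\nu_0/2,\nu_0])$ as $\delta\to0$. Set $\nu u=\nu u_0-\chi D_\delta$, where the cutoff $\chi$ equals $1$ on $[0,\nu_0/2]$ and vanishes near $\nu_0$. Then $u\ge\nu^2$, with equality on $(0,\delta]$. By \eqref{calabi}, $\Sc(g_u)\ge1$ for small $\delta$. Fix such a $\delta$ and take $\e<\delta$.

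\emph{The third piece.} The bounded function $2x^2/(1+x)^2$ has second derivative $4(1-2x)/(1+x)^4$. Cutting it off far out and rescaling, we find $Q\ge0$ on $[0,1]$ that vanishes near $1$ and satisfies
\[
Q=2x^2+O(x^3),\qquad Q''\le4-cx\quad\text{for some }c>0 .
\]
On $Y'\times D^4$ use $g_u$ with $\nu u=\nu^3+\e^2Q(\nu/\e)$. This metric is smooth and has $u=\nu^2$ near the boundary. By \eqref{calabi}, its scalar curvature is at least $c/\e-6-C_{Y'}$.

\emph{The middle piece.} Choose a positive function $\psi$ on $X$ that equals $e^{-t}$ on both collars. On $X\times\R_\varphi$ choose a $\varphi$-invariant metric $\hat g$ compatible with $\hat\theta=\psi(\lambda+d\varphi)$. We require that on the negative collar
\[
\hat g=\hat\theta^2+h_Y+\frac{d\psi^2}{\psi^2}+\psi^2d\varphi^2,
\]
and likewise, with $h_{Y'}$, on the positive collar. Substitute $\e\varpi$ for $d\varphi$ in $\hat g$, and add $\e\psi g_Q$. The result is a metric on $X\times S^3$ compatible with $\psi(\lambda+\e\varpi)$. On the collars it is $g_u$, with $\nu=\e\psi$ and $u=\nu^2$.

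Take a $\varphi$-invariant orthonormal frame of $\hat g$, and replace $\p_\varphi$ by $R/\e$. Complete it with the horizontal lift of a $g_Q$-orthonormal frame, divided by $\sqrt{\e\psi}$. The bracket of the two new vectors has vertical part $\pm\psi^{-1}\p_\varphi$. So the only structure functions that depend on $\e$ are those of $(\C P^1,\e\psi g_Q)$, and \eqref{frame} gives
\[
\Sc=\frac4{\e\psi}+O(1).
\]
For small $\e$, all three pieces therefore have positive scalar curvature.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

We need two more $h$-principles.
\begin{itemize}
\item A formal isocontact embedding of a closed contact manifold, of codimension at least four, can be deformed through formal isocontact embeddings to a genuine one (Gromov \cite{Gr}; see \cite[Section 12.3]{EMi}).
\item Let $X$ be a connected almost symplectic cobordism of dimension at least six between nonempty contact manifolds, the negative one being overtwisted. Then $X$ has a Liouville cobordism structure with these ends, in the given homotopy class relative to the boundary (Eliashberg-Murphy \cite[Theorem 1.1]{EMu}).
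\end{itemize}

By Theorem \ref{hprinciple}, it is enough to find one scalar positive structure in the class of $\M_1$. By induction we may assume that $W$ has a single handle. A handle of index $0$ adds a standard sphere, which has a round compatible metric.

So let the handle be attached along $S^k\times D^{j+4}\subset\M_0$, where $j=2n-3-k\ge1$. Embed $S^j\times D^4$ in $D^{j+4}$ in the standard way, and put $Y=S^k\times S^j$. Let $X$ be the trace of the surgery on $S^k\times\{\mathrm{pt}\}\subset Y$. It is a connected cobordism of dimension $2n-2\ge6$ from $Y$ to $Y'=S^{2n-3}$, and
\[
W\cong\big(\M_0\times[-1,0]\big)\cup_{Y\times D^4}\big(X\times D^4\big).
\]

Let $\mathcal J$ be the almost complex structure of $W$. We may assume that along $\M_0\times\{-1\}$ it is given by the scalar positive structure $\cH_0$. The pair
\[
\big(SO(2n+2)/U(n+1),\ SO(2n-2)/U(n-1)\big)
\]
is $(2n-3)$-connected, and $X$ has the homotopy type of a complex of dimension at most $2n-3$. So after a homotopy, $\mathcal J=\mathcal J_X\oplus i$ on $X\times D^4$. By \cite{BEM} we may further assume that $\mathcal J_X$ induces overtwisted contact structures on $Y$ and $Y'$.

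The restriction of $\mathcal J$ to $\M_0\times[-1,0]$ is a homotopy of almost contact structures. It makes $Y\to(\M_0,\cH_0)$ a formal isocontact embedding with trivialized complex normal bundle. Deform it to a genuine isocontact embedding, carrying the trivialization and the tubular neighborhood along. This changes the attaching map by an isotopy and $\mathcal J$ by a homotopy. Afterwards $Y$ is a contact submanifold, and $\mathcal J$ may be taken to be the structure of the symplectization on $\M_0\times[-1,0]$.

By Eliashberg-Murphy, $X$ has a Liouville form in the relative homotopy class of $\mathcal J_X$. Hence $W$ is a Liouville cobordism as in \eqref{pieces}, in the homotopy class of $\mathcal J$. Its positive boundary lies in the almost contact class of $\M_1$, and it is scalar positive by Proposition \ref{fibered}. \hfill$\Box$

\begin{corollary}\label{examples}
Let $n\ge4$. A closed contact manifold $(\M^{2n+1},\cH)$ is scalar positive in each of the following cases:
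\begin{enumerate}
\item $\cH$ is homotopic to a Stein fillable contact structure;
\item $\M$ is the standard sphere and $n\not\equiv3\pmod4$;
\item the almost contact class of $\cH$ bounds a compact almost complex manifold $W$ with $(W,\M)$ $4$-connected.
\end{enumerate}
\end{corollary}

\begin{proof}
A Stein domain of dimension $2n+2$ has handles of index at most $n+1\le2n-3$. So the first case follows from Theorem \ref{B} with $\M_0$ empty.

In the second case $\pi_{2n+1}(SO/U)=0$, so the stable complex structure of $\cH$ extends over the ball. By Bowden-Crowley-Stipsicz \cite[Theorem 1.2]{BCS}, the class of $\cH$ then contains a Stein fillable structure.

In the third case, Wall's theorem \cite{Wa} shows that $W$ is built on $\M$ with handles of index at least $5$. The dual decomposition has handles of index at most $2n-3$, and Theorem \ref{B} applies.
\end{proof}

For example, $W=T^{2n-3}\times D^5$ shows that $T^{2n-3}\times S^4$ has scalar positive contact structures. For $n\ge5$ this manifold bounds no Stein domain. Indeed, such a domain would have the same fundamental group, so the projection to $T^{2n-3}$ would extend over it. It would then have nonzero cohomology in degree $2n-3>n+1$.

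\begin{thebibliography}{99}

\bibitem{Av} R. Avdek, \emph{Liouville hypersurfaces and connect sum cobordisms}, J. Symplectic Geom. 19 (2021); arXiv:1204.3145.

\bibitem{BH} C. B\"ar, B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{BW} F. Baudoin, J. Wang, \emph{Curvature dimension inequalities and subelliptic heat kernel gradient bounds on contact manifolds}, Potential Anal. 40 (2014).

\bibitem{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bl} D. Blair, \emph{Riemannian geometry of contact and symplectic manifolds}, 2nd ed., Birkh\"auser, 2010.

\bibitem{BEM} M. S. Borman, Y. Eliashberg, E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{BCS} J. Bowden, D. Crowley, A. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. London Math. Soc. 109 (2014); arXiv:1306.2746.

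\bibitem{CMP} R. Casals, E. Murphy, F. Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019); arXiv:1503.06221.

\bibitem{CCH} J.-H. Cheng, H.-L. Chiu, P. T. Ho, \emph{Connected sum of CR manifolds with positive CR Yamabe constant}, J. Geom. Anal. 31 (2021).

\bibitem{CE} J. Conway, J. Etnyre, \emph{Contact surgery and symplectic caps}, Bull. London Math. Soc. 52 (2020); arXiv:1811.00387.

\bibitem{Di} G. Dietrich, \emph{Contact structures, CR Yamabe invariant, and connected sum}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{EMi} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{EMu} Y. Eliashberg, E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem{EKM} J. Etnyre, R. Komendarczyk, P. Massot, \emph{Tightness in contact metric 3-manifolds}, Invent. Math. 188 (2012).

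\bibitem{GH} J. Ge, Y. Huang, \emph{1/4-pinched contact sphere theorem}, Asian J. Math. 20 (2016).

\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{Hi} N. Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974).

\bibitem{HS} A. Hwang, M. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

\bibitem{St} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992).

\bibitem{T} S. Tanno, \emph{Variational problems on contact Riemannian manifolds}, Trans. Amer. Math. Soc. 314 (1989).

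\bibitem{Wa} C. T. C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).

\end{thebibliography}

\end{document}
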